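\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\begin{center}
{\large\bf Sinai-Ruelle-Bowen measures for piecewise analytic hyperbolic and expanding maps without complexity assumptions}
\end{center}
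\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\medskip

{\bf\large Abstract.} Every injective piecewise real-analytic hyperbolic map in three-dimensional space with two directions of instability, a constant unstable cone and discontinuities transverse to that cone is shown to have finitely many ergodic Sinai-Ruelle-Bowen measures whose basins cover Lebesgue almost every point. Nothing is assumed about the orbit of the singular set or the strength of the expansion. The same method gives absolutely continuous invariant measures for piecewise real-analytic expanding maps in every dimension. Examples show that the three-dimensional result fails for non-injective maps, for maps with one direction of instability, and in finite smoothness.

\section{Introduction}

A Sinai-Ruelle-Bowen measure (SRB measure) is an invariant probability measure whose conditional measures on unstable manifolds are absolutely continuous. Every smooth uniformly hyperbolic attractor carries one, and it describes the statistics of Lebesgue almost every nearby orbit \cite{Bowen,Young2002}.

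For maps with singularities \cite{KatokStrelcyn}, hyperbolicity is not enough, because the singular set may cut unstable manifolds faster than they grow. The general existence theorems exclude this by hypothesis. Pesin \cite{Pesin} and Sataev \cite{Sataev} assume a bound, uniform in time, for the mass that the iterates bring near the singular set; see also \cite{Veconi}. Chernov \cite{Chernov}, Demers and Liverani \cite{DL}, and Baladi and Gou\"ezel \cite{BG} assume that hyperbolicity dominates the complexity, which is the number of smoothness domains of $f^n$ meeting at one point. In dimension three the complexity can grow much faster than the weakest expansion.

The Lozi map and its planar generalizations were treated by Collet and Levy \cite{ColletLevy} and Young \cite{Young1985}. Zhang \cite{Zhang} introduced Lozi-like maps of the cube with two directions of instability. His existence theorem assumes that the singular planes do not return for $N$ steps, where $\lambda^N>2$ and $\lambda$ is the expansion rate.

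The same difficulty occurs for piecewise expanding maps. Absolutely continuous invariant measures exist if the expansion is strong \cite{Saussol,Liverani} or the map is generic \cite{Cowieson}. They need not exist for piecewise $C^r$ maps with $r<\infty$ \cite{TsujiiSing,BuzziNo}. Unconditional results were obtained by Buzzi \cite{BuzziAn} and Tsujii \cite{TsujiiAn} for piecewise analytic maps of the plane, and by Tsujii \cite{TsujiiLin} for piecewise affine maps. To our knowledge, the analytic case in dimension three and higher has remained open, and so has the hyperbolic case with two directions of instability, even for injective piecewise affine maps.

In this paper we settle both cases, the second for maps of $\R^3$ with a constant unstable cone and transverse discontinuities. In particular, for injective analytic maps Zhang's non-return assumption can be deleted. We also obtain finitely many measures that describe almost every orbit. The main step is an entropy inequality: an invariant measure that charges the singular set loses a whole unstable Lyapunov exponent in Ruelle's inequality \cite{Ruelle}, however large the complexity is.

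In the affine case, one studies singular points by lifting the map to bundles of directions \cite{TsujiiLin,KR}. We lift it instead to jets of ideals of analytic functions, and show that the lifted measure can spread only along vector fields preserving these ideals. Such vector fields go back to Saito \cite{Saito}. Using ergodicity to obtain local homogeneity is an idea from rigidity theory \cite{Zimmer,Gromov}, and grading jets by Lyapunov exponents comes from normal form theory \cite{GK}. To pass from entropy to SRB measures we use a version of the boundary pressure of Buzzi, Paccaut and Schmitt \cite{BPS}, followed by the classical arguments of Hopf and Anosov.

Section 2 contains the definitions and statements, Section 3 the proofs, and Section 4 the examples.

\section{Main Results}

Write $\R^d=\R^u\times\R^s$ with $u\ge1$ and $s\ge0$. Fix any norms on the two factors and put $|v|=\max\{|v^u|,|v^s|\}$. The closed $\ve$-neighborhood of a set $A$ is $D(A,\ve)$. If $W$ is a graph over a subset of $\R^u$, then $m_W$ is the lift of Lebesgue measure to $W$. The letter $C$ denotes constants that may change from line to line.

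Let $P_i$, $i\in I$, be finitely many disjoint nonempty bounded open sets whose boundaries have Lebesgue measure zero. Set
\[
R:=\bigcup_i\overline{P_i},\qquad S_\ve:=\{x\in\R^d:\ \operatorname{dist}(x,P_i)\le\ve\text{ for at least two }i\},\qquad S:=S_0 .
\]
We consider maps $f$ with the following properties.
\begin{itemize}
\item[(H0).] $f=f_i$ on $P_i$, where $f_i$ is a $C^2$ diffeomorphism of a neighborhood of $\overline{P_i}$ onto its image, and $f_i(P_i)\subset R$.
\item[(H1).] There are $\lambda>1$, $0<\kappa<1$ and $0<\sigma<\lambda$ such that, for $x\in\overline{P_i}$ and $w=Df_i(x)v$,
\[
|v^s|\le|v^u|\ \Rightarrow\ |w^s|\le\kappa|w^u|\text{ and }|w|\ge\lambda|v|;\qquad |w^s|\ge|w^u|\ \Rightarrow\ |w|\le\sigma|v| .
\]
\item[(H2).] There are $C,\beta>0$ such that $m_W(S_\ve)\le C\ve^\beta$ for $0<\ve\le1$ and every graph $W$ of a $1$-Lipschitz map from a ball of $\R^u$ to $\R^s$.
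\end{itemize}
The map is \emph{hyperbolic} if $\sigma<1$, and \emph{injective} if the sets $f(P_i)$ are disjoint. It is \emph{piecewise analytic} if the $f_i$ are real-analytic and the $P_i$ are semianalytic. The latter means that near each point of $\R^d$ they are finite Boolean combinations of sets $\{g>0\}$ with $g$ analytic.

We extend $f$ to $R\setminus S$ by continuity. The set $G$ of points whose forward orbit stays in $\bigcup P_i$ has full Lebesgue measure in $R$. The \emph{$n$-word} of $x\in G$ lists the pieces visited at times $0,\dots,n-1$, and $f^n_x$ is the composition of the corresponding branches $f_i$.

\begin{remark}\label{rem:H2}
Assumption (H2) is the usual transversality condition and involves no iterate of $f$. It holds if $R$ is cut into pieces by hyperplanes transverse to all $u$-planes in the cone $|v^s|\le|v^u|$. If $s=0$ and $f$ is piecewise analytic, it is automatic. Indeed, $\partial P_i$ lies locally in the zero set of a nonzero analytic function $g$, and $\{|g|\le C\ve\}$ has volume $O(\ve^\beta)$ by Weierstrass preparation.
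\end{remark}

\begin{definition}
An invariant Borel probability measure $\mu$ with $\mu(S)=0$ is an \emph{SRB measure} if its natural extension has two properties:
\begin{itemize}
\item[(i)] almost every backward orbit has, for its sequence of branches, a $u$-dimensional local unstable manifold whose backward images avoid $S$;
\item[(ii)] the conditional measures on unstable manifolds are absolutely continuous.
\end{itemize}
The \emph{basin} of $\mu$ is the set of $x$ for which $\frac1n\sum_{k<n}\delta_{f^kx}\to\mu$ weakly.
\end{definition}

We need two groups of standard facts. Given $r,K_0>0$, a \emph{disc} is the graph $W$ of a map $\varphi$ on a closed ball of radius $r$ in $\R^u$, with $\|D\varphi\|\le\kappa$ and $\operatorname{Lip}(D\varphi)\le K_0$. Its part over the concentric ball of radius $r/2$ is $\frac12W$. A \emph{horizontal plane} is a set $\R^u\times\{c\}$. For $x\in G\cap W$, put
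\[
B_n(x,\rho):=\{y\in W:\ |f^k_xy-f^kx|\le\rho,\ 0\le k\le n\},\qquad J_n(x):=\Big|\det\frac{\partial (f^n)^u}{\partial x^u}(x)\Big| .
\]
After an arbitrarily small change of the constants, (H1) holds on a neighborhood of each $\overline{P_i}$.

\begin{lemma}\label{discs}
Assume (H0) and (H1). There is $K_0$ such that the following holds for all small $r$. Let $W$ be a disc, $x\in G\cap\frac12W$ and $\rho\le r/2$; or let $W$ be a horizontal plane, $x\in G\cap W$ and $\rho\le r$.
\begin{itemize}
\item[(i)] $f^n_x$ maps $B_n(x,\rho)$ onto a graph over the ball of radius $\rho$ about $(f^nx)^u$, and each of the $n$ steps expands distances by at least $\lambda$. If $W$ is horizontal and $\rho=r$, the image is a disc, denoted by $W_n(x)$.
\item[(ii)] The Jacobian of this map equals $J_n(x)$ up to a bounded factor. Also $J_{n+k}(x)$ equals $J_n(x)J_k(f^nx)$ up to a bounded factor.
\item[(iii)] Let $\sigma<1$, and let $W,W'$ be discs at a small distance $\eta$. There is a point $\pi x\in W'$, Borel in $x$, with $|f^n_x\pi x-f^nx|\le C\eta\sigma^n$ for all $n\ge0$. For $\rho\le r/4$, the set $\{y\in W':|f^k_xy-f^k_x\pi x|\le\rho,\ 0\le k\le n\}$ has measure at least $C^{-1}\rho^uJ_n(x)^{-1}$.
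\end{itemize}
\end{lemma}

These are the graph transform and distortion estimates for a fixed sequence of smooth branches \cite[Section 6.2]{KH}, and the singularities play no part in them. They apply because, by (H1), the map induced by $Df^n$ on the quotient by a plane of slope at most $\kappa$ has norm at most $\sigma^n/(1-\kappa)$. Slopes therefore converge at the rate $(\sigma/\lambda)^n$, and curvatures stay bounded.

\begin{lemma}\label{algebra}
Let $\cO$ be the ring of real-analytic germs at a point of $\R^d$, with maximal ideal $\fm$.
\begin{itemize}
\item[(i)] \cite{Matsumura} $\cO$ is Noetherian. Every ideal satisfies $\fa=\bigcap_M(\fa+\fm^M)$ (Krull), and $\dim\cO/(\fa+\fm^M)$ is a polynomial in $M$ for large $M$. If $A\subset B$ are finitely generated modules, there is $c$ with $A\cap\fm^{M+c}B\subset\fm^MA$ for all $M$ (Artin-Rees).
\item[(ii)] \cite{Loj} If $z$ lies in the closure of a semianalytic set $\Gamma$, there is an analytic curve $\gamma$ with $\gamma(0)=z$ and $\gamma(t)\in\Gamma$ for small $t>0$.
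\item[(iii)] The orbits of a smooth semialgebraic action of a real algebraic group are semialgebraic, hence locally closed embedded submanifolds. Consequently they are separated by countably many invariant Borel sets \cite[Section 2.1]{Zimmer}.
\end{itemize}
\end{lemma}

We can now state the results.

\begin{theorem}\label{main}
Let $d=3$ and $u=2$, and let $f$ be an injective, hyperbolic, piecewise analytic map satisfying (H0)--(H2). Then there are finitely many ergodic SRB measures whose basins cover Lebesgue almost all of $R$.
\end{theorem}

\begin{theorem}\label{expanding}
Let $d\ge1$, and let $f$ be a piecewise analytic map satisfying (H0), with $|Df_i(x)v|\ge\lambda|v|$ on $\overline{P_i}$ for some $\lambda>1$. Then the number of ergodic absolutely continuous invariant probability measures is finite and nonzero. Their densities are bounded, and their basins cover Lebesgue almost all of $R$.
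\end{theorem}

In \cite{Zhang}, the cube $R=[0,1]^3$ is cut into boxes by a finite union $S^x$ of planes $x=\text{const}$ and a finite union $S^y$ of planes $y=\text{const}$. Besides $C^2$ regularity, for which we use (H0), the map $f=(f^{(1)},f^{(2)},f^{(3)})$ is subject to three assumptions.
\begin{itemize}
\item[(A1).] Both $|\partial_xf^{(1)}|-|\partial_yf^{(1)}|-|\partial_zf^{(1)}|$ and $|\partial_yf^{(2)}|-|\partial_xf^{(2)}|-|\partial_zf^{(2)}|$ are at least $\lambda>1$.
\item[(A2).] All entries of $Df$ other than $\partial_xf^{(1)}$ and $\partial_yf^{(2)}$ have modulus at most $\lambda/8$.
\item[(A3).] For some $N$ with $\lambda^N>2$, the first $N$ images of $S^x$ miss $S^x$, and those of $S^y$ miss $S^y$.
\end{itemize}
We understand the images of a singular point to be all its one-sided limits.

\begin{corollary}\label{cube}
A map of the cube satisfying (H0), (A1) and (A2) has an SRB measure in each of the following cases:
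\begin{itemize}
\item[(i)] it is injective and piecewise analytic;
\item[(ii)] $\lambda>2$;
\item[(iii)] (A3) holds with $\lambda^{N+1}>4$.
\end{itemize}
If moreover $\lambda\le5$, the whole conclusion of Theorem \ref{main} holds.
\end{corollary}

Both theorems rest on an entropy inequality. Let $\Sigma$ be the set of sequences $\omega=(x_n,i_n)_{n\in\mathbb Z}$ in $R\times I$ that are limits of true orbits. That is, there are orbit segments $(p^k_n)_{|n|\le k}$ in $\bigcup P_i$ such that, for each $n$, $p^k_n\to x_n$ and $p^k_n\in P_{i_n}$ for large $k$. This set is compact and invariant under the shift $T$. For an ergodic measure $\nu$ on $\Sigma$, let $h(\nu)$ be its entropy and $\chi_1\ge\dots\ge\chi_d$ the Lyapunov exponents of $Df_{i_0}(x_0)$. Call $\nu$ \emph{singular} if $\nu(x_0\in S)>0$.

\begin{theorem}\label{entropy}
Let $f$ be a piecewise analytic map satisfying (H0), and let $\nu$ be ergodic and singular.
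\begin{itemize}
\item[(a)] If $\chi_d>0$, then $h(\nu)\le\chi_1+\dots+\chi_{d-1}$.
\item[(b)] If $d=3$, $f$ is injective and $\chi_2>0>\chi_3$, then $h(\nu)\le\chi_1$.
\end{itemize}
\end{theorem}

\section{The existence of SRB measures}

We first prove Theorem \ref{entropy} (Lemmas \ref{ruelle}--\ref{eigen}), and then construct the measures (Lemmas \ref{packing}--\ref{basins}).

We begin with a form of Ruelle's inequality that counts only the directions in which the measure spreads. The \emph{tangent cone} of a set $A$ at $Z$ consists of the nonnegative multiples of limits of $(Z'-Z)/|Z'-Z|$ as $Z'\to Z$ in $A$. Write $\theta^\pm=\max\{\pm\theta,0\}$.

\begin{lemma}\label{ruelle}
Let $Y$ be a submanifold of a Euclidean space, and let $F_i$, $i\in I$, be $C^1$ diffeomorphisms between open subsets of $Y$. Let $(Z_n,i_n)=(Z_0,i_0)\circ T^n$ be a process on an invertible ergodic system $(\Omega,T)$. Assume that $Z_0$ lies in a fixed compact subset of the domain of $F_{i_0}$, and that $Z_1=F_{i_0}(Z_0)$.

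Let $E(\omega)\subset T_{Z_0}Y$ be a measurable invariant subspace with Lyapunov exponents $\theta_j$. Suppose that $\Omega$ is, up to a null set, a countable union of measurable sets $\Omega_k$ such that, for $\omega\in\Omega_k$, the tangent cone of $Z_0(\Omega_k)$ at $Z_0(\omega)$ lies in $E(\omega)$. Then the entropy $h$ of the process satisfies
\[
h\le H(i_0\mid Z_0)+\sum_j\theta_j^+\qquad\text{and}\qquad h\le H(i_{-1}\mid Z_0)+\sum_j\theta_j^- .
\]
\end{lemma}

\begin{proof}
The second inequality is the first one for $T^{-1}$. To prove the first, put $\Theta=\sum\theta_j^+$. Let $w=(i_0,\dots,i_{L-1})$, let $F_w$ be the corresponding composition, and let $Q_n$ be the dyadic cube of side $\delta$ containing $Z_n$. The entropy of $T^L$ for the partition $(Q_0,w)$ tends to $Lh$ as $\delta\to0$, and it is at most
\[
H(w\mid Q_0)+H(Q_L\mid Q_0,w).
\]
The first term tends to $H(w\mid Z_0)$. This is at most $LH(i_0\mid Z_0)$, because $Z_0,i_0,\dots,i_{n-1}$ determine $Z_n$.

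We have $\|DF_w\|\le C_1^L$, and for small $\delta$ the map $F_w$ differs from its linearization by at most $\delta$ on each cube. So $Q_L$ takes at most $C^L$ values once $(Q_0,w)$ is given. Fix $\ve>0$, and choose $k_0$ such that $\Omega_1\cup\dots\cup\Omega_{k_0}$ has measure greater than $1-\ve$. Call $\omega$ \emph{good} if it lies in some $\Omega_k$ with $k\le k_0$ and satisfies two conditions:
\begin{itemize}
\item the product of those singular values of $DF_w|E(\omega)$ that exceed $1$ is at most $e^{L(\Theta+\ve)}$;
\item $Z_0(\Omega_k)\cap Q_0$ lies within $C_1^{-L}\delta$ of $Z_0(\omega)+E(\omega)$.
\end{itemize}
If $L$ is large and then $\delta$ is small, the good set has measure greater than $1-2\ve$.

Consider the good points with given $Q_0$, $w$ and $k$, and linearize at one of them. Their images $Z_L$ lie within $C\delta$ of an ellipsoid whose semi-axes are $C\delta$ times the singular values of $DF_w|E$. Hence they occupy at most $Ce^{L(\Theta+\ve)}$ cubes, and
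\[
H(Q_L\mid Q_0,w)\le\log(k_0+1)+\log C+L(\Theta+\ve)+2\ve L\log C .
\]
Divide by $L$, and let $\delta\to0$, $L\to\infty$ and $\ve\to0$ in this order.
\end{proof}

Now let $f$ and $\nu$ be as in Theorem \ref{entropy}. The point $x_0$ does not determine $i_0$. We shall construct a finite-dimensional datum $Z$ that almost does.

The sets $P_i$ and $f(P_i)$ are semianalytic. Cover $R$ by finitely many open balls, on each of which all these sets are described by the signs of finitely many nonzero analytic functions. List these functions as $g_j:V_j\to\R$, $j\in J$. The orbit segments in the definition of $\Sigma$ can be perturbed to avoid the zeros of all $g_j$, and we use only such segments.

For an index $a=(j,n)\in J\times\mathbb Z$, put $g_a^k=g_j(p^k_n)$ if this is defined, and $g_a^k=1$ otherwise. After passing to a subsequence, all the limits
\[
q_{ba}=\lim_{k\to\infty}g_b^k/|g_a^k|\in[-\infty,\infty]
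\]
exist. The pairs $(\omega,(q_{ba}))$ obtained in this way form a compact metrizable shift-invariant space $\Omega$ that projects onto $\Sigma$. Lift $\nu$ to an ergodic measure on $\Omega$. Points of $\Omega$ will again be called $\omega$.

Fix $\omega$, write $p^k=p^k_0$, and let $\cO$ be the ring of germs at $x_0$. Let $f^n_\omega$, $n\in\mathbb Z$, be the composition of branches or inverse branches along $\omega$. Call $a=(j,n)$ \emph{active} if $x_n\in V_j$. In that case the germ $g_a:=g_j\circ f^n_\omega\in\cO$ satisfies $g_a(p^k)=g_a^k$ for large $k$. For active $a$, define
\[
\fa_a:=\big(g_b:\ b\text{ active},\ |q_{ba}|<\infty\big)\subset\cO,\qquad
\ell_a(\psi):=\lim_{k\to\infty}\frac{\psi(p^k)}{|g_a(p^k)|}\quad(\psi\in\fa_a).
\]
If $\psi=\sum c_bg_b$, the limit is $\sum c_b(x_0)q_{ba}$. So $\ell_a$ is a linear functional that depends only on $\omega$ and vanishes on $\fm\fa_a$. Moreover, $\ell_a(g_a)=\pm1$ is the sign of $g_a(p^k)$ for large $k$.

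One of $q_{ab}$, $q_{ba}$ is always finite, so the ideals $\fa_a$ form a chain. If $\fa_b=\fa_a$, then $\ell_b$ is a positive multiple of $\ell_a$. If $\fa_b\subsetneq\fa_a$, then $q_{ba}=0$, and $\ell_a$ vanishes on $\fa_b$.

The \emph{label} of an ideal $\fa$ is the sequence $(\dim\cO/(\fa+\fm^M))_{M\ge1}$. By Lemma \ref{algebra}(i), there are only countably many labels, and distinct ideals of a chain have distinct labels. The label of $\fa_a$ is Borel in $\omega$, since $\fa_a$ modulo $\fm^M$ is spanned by countably many Borel vectors. The whole construction is equivariant under $\psi\mapsto\psi\circ f_{i_0}^{-1}$. Hence the set of labels that occur at $\omega$ is almost surely constant. It contains the label of a proper ideal: if $x_0\in S$, then some $g_j$ vanishes at $x_0$, and $\fa_{(j,0)}\subset\fm$.

Given $\ve>0$, choose finitely many of these labels, including one of a proper ideal, so that with probability at least $1-\ve$ the labels of all the ideals $\fa_{(j,0)}$ have been chosen. For each chosen label $l$, we obtain equivariant objects
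\[
\fa_l,\qquad \fb_l:=\ker\ell_l,\qquad \fa_l^+:=\{\psi\in\fa_l:\ \ell_l(\psi)\ge0\}.
\]
Here $\fb_l$ is an ideal of codimension one in $\fa_l$. By Krull's theorem, there is a least $M_0\ge2$ such that $\fa_l\cap\fm^{M_0}\subset\fb_l$ for all $l$. By ergodicity, $M_0$ is almost surely constant.

Identify $\cO/\fm^M$ with the truncated polynomial algebra $A_M$ by Taylor expansion at $x_0$. For $M\ge M_0$, the image of $\fa_l^+$ is a half-space in a subspace of $A_M$ of fixed dimension. Tuples of such half-subspaces form a compact semialgebraic manifold $\mathcal H_M$. Put
\[
Z^M(\omega):=\big(x_0,(\fa_l^+\bmod\fm^M)_l\big)\in\R^d\times\mathcal H_M,\qquad Z:=Z^{M_0}.
\]
Local analytic diffeomorphisms of $\R^d$ act smoothly on $\R^d\times\mathcal H_M$. If $F_i$ denotes the action of $f_i$, then $Z\circ T=F_{i_0}(Z)$.

Suppose that $\fa_{(j,0)}$ has the chosen label $l$. Then $l$ is the only chosen label for which $g_j$ lies in $\fa_l+\fm^{M_0}$ but not in $\fb_l+\fm^{M_0}$. So the sign of $g_j(p^k)$ can be read from $Z$. These signs tell which of the sets $P_i$ and $f(P_i)$ contain $p^k$. Thus $i_0$ equals a function of $Z$ with probability at least $1-\ve$, and so does $i_{-1}$ if $f$ is injective. By Fano's inequality, as $\ve\to0$,
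\begin{equation}\label{fano}
H(i_0\mid Z)\to0,\qquad\text{and}\qquad H(i_{-1}\mid Z)\to0\ \text{ if $f$ is injective.}
\end{equation}

Next we find the directions in which $Z$ spreads. Let $\cX$ be the $\cO$-module of germs of analytic vector fields at $x_0$. Each $X\in\cX$ induces a tangent vector $X\cdot Z$ at $Z$, which depends only on $X$ modulo $\fm^{M_0}\cX$. Set
\[
\fg:=\{X\in\cX:\ X\fa_l\subset\fa_l\text{ for all }l\},\qquad \fg_0:=\{X\in\fg:\ X\cdot Z=0\},\qquad E:=\fg\cdot Z\cong\fg/\fg_0 .
\]
Then $\fg$ is a Lie algebra, and $\fg_0$ consists of those $X\in\fg$ that vanish at $x_0$ and preserve every $\fb_l$.

Choose finitely many generators $\psi_{lk}$ of each $\fa_l$. Then $\fg$ is the kernel of the $\cO$-linear map $\cX\to\bigoplus_{l,k}\cO/\fa_l$, $X\mapsto(X\psi_{lk})$. Applying Artin-Rees to the image of this map shows that, for all $M$ larger than some $M(\omega)>M_0$,
\begin{equation}\label{AR}
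X\psi_{lk}\in\fa_l+\fm^M\text{ for all }l,k\quad\Longrightarrow\quad X\in\fg+\fm^{M_0+1}\cX .
\end{equation}
In particular, $\fg$ modulo $\fm^{M_0}\cX$ is the eventual value of a sequence of Borel subspaces. So $E$ is measurable. It is invariant because the ideals are equivariant.

\begin{lemma}\label{cone}
The process $(Z\circ T^n,i_n)$ and the subspace $E$ satisfy the hypotheses of Lemma \ref{ruelle}.
\end{lemma}

\begin{proof}
The orbit of the second component of $Z^M$ under the algebraic group $\operatorname{Aut}(A_M)$ is $T$-invariant. By Lemma \ref{algebra}(iii) and ergodicity, after discarding a null set we may assume that for every $M$ this orbit does not depend on $\omega$.

Each $\fa_l$ is generated by finitely many germs $g_b$, and each $g_b$ is the germ of a function specified by an index $j$ and a finite word. So $\Omega$ is a countable union of Borel sets, on each of which the generators $\psi_{lk}$ are germs of fixed analytic functions. Let $\omega$ and $\omega_n$ belong to one of these sets, and suppose that
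\[
\delta_n:=|Z(\omega_n)-Z(\omega)|\to0,\qquad \big(Z(\omega_n)-Z(\omega)\big)/\delta_n\to v .
\]
We must show that $v\in E(\omega)$.

Fix $M>M(\omega)$. The subspace $\fa_l\bmod\fm^M$ is the image of a matrix that depends analytically on $x_0$ and has the same rank at $\omega_n$ and $\omega$. It therefore moves by $O(\delta_n)$. The half-space in it is the preimage of the half-space at level $M_0$. Hence $Z^M(\omega_n)-Z^M(\omega)=O(\delta_n)$.

The common orbit is an embedded submanifold, and the group maps onto it by a submersion. So there are polynomial maps $H_n=\mathrm{id}+O(\delta_n)$ of degree less than $M$ that carry $Z^M(\omega)$ to $Z^M(\omega_n)$. Along a subsequence, $(H_n-\mathrm{id})/\delta_n$ converges to a polynomial vector field $X$, and $v=X\cdot Z(\omega)$.

Since $\psi_{lk}\in\fa_l(\omega_n)$, we have $\psi_{lk}\circ H_n-\psi_{lk}\in\fa_l(\omega)+\fm^M$. Dividing by $\delta_n$ and taking the limit in $A_M$ gives $X\psi_{lk}\in\fa_l(\omega)+\fm^M$. By \eqref{AR}, $v\in E(\omega)$.
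\end{proof}

Let $\theta_1\ge\dots\ge\theta_e$ be the Lyapunov exponents on $E$, where $e=\dim E$. The next lemma turns them into the eigenvalues of a single operator.

\begin{lemma}\label{euler}
For almost every $\omega$, there is $\cE\in\fg_0$ such that $D\cE(x_0)$ has eigenvalues $\chi_1,\dots,\chi_d$, and the operator $\cL X:=[X,\cE]$ has eigenvalues $\theta_1,\dots,\theta_e$ on $\fg/\fg_0$.
\end{lemma}

\begin{proof}
We use Oseledets' theorem for bounded invertible cocycles. The Oseledets space with exponent $\theta$ consists of the vectors whose $n$th iterate has norm at most $e^{n\theta+o(|n|)}$ as $n\to\pm\infty$. Every measurable invariant subspace is the sum of its intersections with these spaces.

Apply this for all $M$ to the cocycle $\psi\mapsto\psi\circ f_{i_0}^{-1}$ on $A_M$. Fix a typical $\omega$ and $M>M(\omega)$. Say that the elements of the Oseledets space with exponent $-\tau$ have \emph{weight} $\tau$. The cocycle preserves products, so weights add under multiplication. The weights on the cotangent space $\fm/\fm^2$ are $\chi_1,\dots,\chi_d$. We can therefore choose analytic coordinates $\xi_1,\dots,\xi_d\in\fm$ whose classes in $A_M$ have these weights. The monomial $\xi^\alpha$ has weight $\alpha\cdot\chi$, so the vector field
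\[
\cE_0:=\sum_j\chi_j\xi_j\,\partial/\partial\xi_j
\]
acts on $A_M$ as multiplication by the weight. Hence it preserves the images of $\fa_l$ and $\fb_l$, which are invariant subspaces, and $\cE_0\cdot Z=0$. By \eqref{AR}, there is $\cE\in\fg_0$ congruent to $\cE_0$ modulo $\fm^{M_0+1}\cX$.

The space $\cX/\fm^{M_0}\cX$ embeds equivariantly in $\operatorname{Hom}(A_{M_0+1},A_{M_0})$. The field $\xi^\alpha\partial/\partial\xi_j$ raises weights by $\alpha\cdot\chi-\chi_j$, so it lies in the Oseledets space with exponent $\chi_j-\alpha\cdot\chi$. Modulo $\fm^{M_0}\cX$, it is also an eigenvector of $\cL$ with this eigenvalue. Thus $\cL$ multiplies each Oseledets space of $\cX/\fm^{M_0}\cX$ by its exponent. The same then holds on the invariant image of $\fg$. It holds on $E$ as well, because the map $X\mapsto X\cdot Z$ is bounded and equivariant.
\end{proof}

\begin{lemma}\label{eigen}
One has $e\le d-1$. Moreover:
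\begin{itemize}
\item[(a)] if $\chi_d>0$, then $\sum\theta_j^+\le\chi_1+\dots+\chi_{d-1}$;
\item[(b)] if $d=3$ and $\chi_2>0>\chi_3$, then $\min\{\sum\theta_j^+,\sum\theta_j^-\}\le\chi_1$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a typical $\omega$. Choose the generators so that $\psi_{l0}=g_a$, where $\fa_l=\fa_a$, and put $g=\prod_l\psi_{l0}$. Since one of the ideals is proper, $g(x_0)=0$. On the set $\{g\ne0\}$ near $x_0$, consider the chart of the blow-up
\[
\Psi(x):=\big(x,(\psi_{lk}(x)/\psi_{l0}(x))_{l,k}\big)\in\R^{d'} .
\]
Its image $\Gamma$ is a $d$-dimensional manifold. The points $\Psi(p^k)$ converge to a point $z$, near which $\Gamma$ is semianalytic. We also regard $g$ as a function on $\R^{d'}$.

For $X\in\fg$, each quotient $X\psi_{lk}/\psi_{l0}$ is an analytic function of $\Psi$. Hence $\Psi_*X$ extends to an analytic vector field $\tilde X$ near $z$, and $Xg/g$ extends to an analytic function $c_X$. The local flow of $\tilde X$ preserves $\Gamma$, because $\Gamma$ is closed in $\{g\ne0\}$ and $\tilde Xg=c_Xg$ on $\Gamma$. Taking limits along $p^k$, we see that the components of $\tilde X(z)$ are $X(x_0)$ and
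\[
\frac{\ell_l(X\psi_{lk})\,\ell_l(\psi_{l0})-\ell_l(\psi_{lk})\,\ell_l(X\psi_{l0})}{\ell_l(\psi_{l0})^2}.
\]
They all vanish exactly when $X(x_0)=0$ and each $\ell_l\circ X$ is a multiple of $\ell_l$, that is, when $X\in\fg_0$. So $X\mapsto\tilde X(z)$ identifies $E$ with a subspace of $\R^{d'}$.

Choose $X_1,\dots,X_e\in\fg$ that give a basis of $E$. Choose an affine map $\phi:\R^{d'}\to\R^e$ with $\phi(z)=0$ whose linear part sends the $\tilde X_j(z)$ to the standard basis. Let $\gamma$ be a curve as in Lemma \ref{algebra}(ii), and put
\[
\tilde\Phi(w,t):=\exp\Big(\sum_jw_j\tilde X_j\Big)\gamma(t).
\]
This map is analytic near $0\in\R^e\times\R$ and takes values in $\Gamma$ for $t>0$. The function $g\circ\tilde\Phi$ is $t^{n_0}$ times a unit, with $n_0\ge1$. After an analytic change of the variables $(w,t)$ that preserves the sign of $t$, we may assume that
\begin{equation}\label{normal}
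\phi\circ\tilde\Phi=w,\qquad g\circ\tilde\Phi=\pm t^{n_0}.
\end{equation}
So $\tilde\Phi$ is an immersion into $\Gamma$ for $t>0$, and $e+1\le d$.

(a) Let $p\le d-1$ be the number of positive $\theta_j$; we may assume $p\ge1$. Let $\Lambda\subset\bigwedge^p\cX$ be the module of $p$-vector fields spanned by exterior products of elements of $\fg$. Extend $\cL$ to $p$-vector fields, and to $\bigwedge^pE$, by the Leibniz rule. The map
\[
\Lambda\to\textstyle\bigwedge^pE,\qquad \Xi\mapsto\lim_k\Psi_*\big(\Xi(p^k)\big),
\]
is well defined and onto. It commutes with $\cL$ and vanishes on $\fm\Lambda$. By Artin-Rees, it vanishes on $\Lambda\cap\fm^M\bigwedge^p\cX$ for large $M$. So every eigenvalue of $\cL$ on $\bigwedge^pE$ is an eigenvalue on $\bigwedge^p\cX/\fm^M\bigwedge^p\cX$.

On the latter space, $\cL$ preserves the filtration by powers of $\fm$, and acts on the successive quotients through the linear part of $\cE$. Its eigenvalues are therefore
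\[
\chi_{j_1}+\dots+\chi_{j_p}-\alpha\cdot\chi,\qquad j_1<\dots<j_p,\quad \alpha\in\mathbb Z_{\ge0}^d .
\]
Since all $\chi_j$ are positive, $\theta_1+\dots+\theta_p\le\chi_1+\dots+\chi_{d-1}$.

(b) The minimum is zero unless $e=2$ and $\theta_1>0>\theta_2$, so assume this. Let $\Phi$ be the projection of $\tilde\Phi$ to $\R^3$. It is a local diffeomorphism for $t>0$. By \eqref{normal}, the pull-back of $X\in\fg$ under $\Phi$ is
\[
X^*=\sum_{j=1}^2\big((\tilde X\phi_j)\circ\tilde\Phi\big)\,\partial_{w_j}+\frac{c_X\circ\tilde\Phi}{n_0}\,t\,\partial_t ,
\]
which is analytic at $0$. The map $X\mapsto X^*(0)$ identifies $E$ with the plane $t=0$. Also $\cE^*(0)=0$ and $[X,\cE]^*(0)=D\cE^*(0)X^*(0)$. Hence $D\cE^*(0)$ has eigenvalues $\theta_1$, $\theta_2$ and $\eta:=c_{\cE}(z)/n_0$.

There are analytic functions $c_1(t),c_2(t)$, vanishing at $0$, such that on the axis $w=0$
\[
\cE^*-c_1X_1^*-c_2X_2^*=b(t)\,t\,\partial_t,\qquad b(0)=\eta .
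\]
Differentiating $D\Phi\,X^*=X\circ\Phi$ gives $\partial_{X^*}D\Phi=(DX\circ\Phi)D\Phi-D\Phi\,DX^*$. Combine these identities for $\cE,X_1,X_2$ with the coefficients $1,-c_1,-c_2$. For the matrix $U(t):=D\Phi(0,t)$, we get
\begin{equation}\label{ode}
b\,t\,U'=AU-UB,\qquad A(0)=D\cE(x_0),\quad B(0)=D\cE^*(0),
\end{equation}
with $A(t)$ and $B(t)$ analytic.

Since $\det U\not\equiv0$, the Smith normal form over the ring of convergent series in $t$ gives $U=U_1\operatorname{diag}(t^{n_1},t^{n_2},t^{n_3})U_2$, with $U_1,U_2$ invertible and $n_j\ge0$. Absorbing $U_1$ and $U_2$ preserves the form of the equation in \eqref{ode} and only conjugates $A(0)$ and $B(0)$. The equation becomes
\[
b\,n_i\,t^{n_i}\delta_{ij}=A_{ij}t^{n_j}-t^{n_i}B_{ij}.
\]
Thus $A_{ij}(0)=0$ if $n_j<n_i$, and $B_{ij}(0)=0$ if $n_j>n_i$. If $n_j=n_i$, then $B_{ij}(0)=A_{ij}(0)-\eta n_i\delta_{ij}$. So both matrices are block triangular, and their diagonal blocks differ by scalars. After renumbering the $n_j$, we have the equality of multisets
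\[
\{\theta_1,\theta_2,\eta\}=\{\chi_1-n_1\eta,\ \chi_2-n_2\eta,\ \chi_3-n_3\eta\}.
\]
If $\eta<0$, the right side contains at least two positive numbers and the left side only one. Hence $\eta\ge0$, and $\theta_1\le\chi_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{entropy}]
The system $(\Sigma,\nu)$ is a factor of the process $(Z\circ T^n,i_n)$. By Lemmas \ref{ruelle}, \ref{cone} and \ref{eigen}, $h(\nu)$ exceeds the stated bound by at most $H(i_0\mid Z)$ in case (a), and by at most $\max\{H(i_0\mid Z),H(i_{-1}\mid Z)\}$ in case (b). Let $\ve\to0$ and use \eqref{fano}.
\end{proof}

We turn to the construction of SRB measures. Analyticity is no longer needed, and we assume (H0)--(H2).

Two points $x,y\in G$ are \emph{$n$-close} if they have the same $n$-word and $|f^kx-f^ky|\le r/2$ for $0\le k\le n$. A set $F\subset G$ is \emph{$n$-separated} if no two of its points are $n$-close. Put
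\[
\|F\|_n:=\sum_{x\in F}J_n(x)^{-1},\qquad b_n:=\sup\|F\|_n ,
\]
where the supremum is over all discs $W$ and all $n$-separated sets $F\subset\frac12W\cap S_{r\lambda^{-n}}$. For given $n$, a time $k<n$ is \emph{critical} for $x$ if $f^kx\in S_{r\lambda^{k-n}}$. Let $\Delta$ be the largest number of pieces met by a ball of radius $r$.

\begin{lemma}\label{packing}
Let $F$ be an $n$-separated subset of a horizontal plane $W$, or of $\frac12W$ for a disc $W$. If each point of $F$ has at most $k_0$ critical times, then
\[
\|F\|_n\le C\Delta^{k_0}\,m_W\big(D(F,r\lambda^{-n})\big).
\]
\end{lemma}

\begin{proof}
The sets $B_n(x,r/4)$, $x\in F$, lie in $D(F,r\lambda^{-n})$ and have measure at least $C^{-1}J_n(x)^{-1}$. It suffices to show that a point $y$ lies in at most $\Delta^{k_0}$ of them.

The points $x\in F$ with $y\in B_n(x,r/4)$ have distinct $n$-words. Arrange these words in a tree. For all $x$ below a vertex of depth $k$, the points $f^kx$ lie within $r\lambda^{k-n}/4$ of the same point $f^k_xy$. So the vertex has at most $\Delta$ children, and if it has two or more, then $k$ is critical for all these $x$. Each path from the root therefore meets at most $k_0$ branching vertices, and there are at most $\Delta^{k_0}$ leaves.
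\end{proof}

\begin{lemma}\label{boundary}
Suppose that $\sigma<1$, and that $h(\nu)<\chi_1+\dots+\chi_u$ for every singular ergodic $\nu$. Then $b_n$ decays exponentially.
\end{lemma}

\begin{proof}
Suppose not. Then along a subsequence there are sets $F_n$, as in the definition of $b_n$, with $\liminf\frac1n\log\|F_n\|_n\ge0$.

Consider the sequences $(f^kx,i_k,E^u_k)_{k\ge0}$, where $x\in G$ has itinerary $(i_k)$, $E^u_0$ is a $u$-plane of slope at most $\kappa$, and $E^u_k=Df^kE^u_0$. Their closure is a compact shift space. On it, let $\varphi$ be minus the logarithm of the Jacobian of $Df_{i_0}|E^u_0$, measured after projection to $\R^u$. This function is continuous, and its Birkhoff sums are $\varphi_n=-\log J_n+O(1)$.

Lift $F_n$ to this space using the tangent planes of its disc, and let $\pi_n$ be the probability measure on it with weights proportional to $e^{\varphi_n}$. Pass to a subsequence along which $\frac1n\sum_{k<n}T^k_*\pi_n$ converges to a measure $\nu$. The lifted sets are $(n,\ve_0)$-separated in Bowen's sense for a fixed $\ve_0>0$. So Misiurewicz's proof of the variational principle \cite[Theorem 9.10]{Walters} gives
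\[
h(\nu)+\int\varphi\,d\nu\ge\liminf\frac1n\log\|F_n\|_n\ge0 .
\]
In the natural extension the past determines $E^u_0$, so we may regard $\nu$ as a measure on $\Sigma$. For each ergodic component, the integral of $-\varphi$ is $\chi_1+\dots+\chi_u$, the sum of the positive exponents. A nonsingular component has $h+\int\varphi\le0$, by Lemma \ref{ruelle} with $Z_0=x_0$ and $E=\R^d$. A singular one has $h+\int\varphi<0$ by hypothesis. Hence almost no component is singular, and $\nu(x_0\in S)=0$.

Given $\ve>0$, choose $\delta$ with $\nu(x_0\in S_\delta)<\ve/2$. Let $F_n'$ consist of the points of $F_n$ that visit $S_\delta$ at most $\ve n$ times before time $n$. Since $S_\delta$ is closed, Markov's inequality gives $\pi_n(F_n')\ge1/2$ for large $n$. Points of $F'_n$ have at most $\ve n+k_\delta$ critical times, with $k_\delta$ independent of $n$. By Lemma \ref{packing} and (H2),
\[
\|F_n\|_n\le C\|F_n'\|_n\le C\Delta^{\ve n+k_\delta}\,m_W(S_{2r\lambda^{-n}})\le C\Delta^{\ve n+k_\delta}\lambda^{-\beta n}.
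\]
For small $\ve$, this contradicts the choice of $F_n$.
\end{proof}

Let $\cW$ be the compact space of discs centered in $R$. By a \emph{seed} we mean a compact set $K\subset G$ that lies in a horizontal plane $\Pi$ and has $m_\Pi(K)>0$. Let $m_K$ be the normalized restriction of $m_\Pi$ to $K$. By Fubini's theorem, every Borel subset of $R$ of positive Lebesgue measure contains a seed.

\begin{lemma}\label{srb}
Suppose that $\sum b_n<\infty$. There is $C_0$ such that, for every seed $K$ and all $n\ge n(K)$,
\begin{equation}\label{dom}
f^n_*m_K\le\int_{\cW}m_{\frac12W}\,d\tau_n(W)
\end{equation}
for a measure $\tau_n$ of mass at most $C_0$. Every weak limit $\mu$ of $\frac1n\sum_{k<n}f^k_*m_K$ is an SRB measure, and it has a bounded density if $s=0$.
\end{lemma}

\begin{proof}
Let $a_n$ be the supremum of $\|F\|_n$ over $n$-separated sets $F\subset K$. It is finite by Lemma \ref{packing}. Fix $L$ and such a set $F$. Lemma \ref{packing} applies with $k_0=L$ to the points of $F$ that have no critical time $k\le n-L$.

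Next consider the points of $F$ for which a given $k\le n-L$ is critical. Take a maximal $k$-separated subset of them, and assign each point $x$ to a $k$-close member $x'$ of this subset. The images $f^kx$ of the points assigned to $x'$ lie in $\frac12W_k(x')\cap S_{r\lambda^{-(n-k)}}$. They are $(n-k)$-separated, because the first $k$ steps expand distances. By Lemma \ref{discs}(ii), these points contribute at most $CJ_k(x')^{-1}b_{n-k}$ to $\|F\|_n$. Hence
\[
a_n\le C\Delta^Lm_\Pi\big(D(K,r\lambda^{-n})\big)+C\sum_{k=0}^{n-L}a_kb_{n-k}.
\]
Choose $L$, independently of $K$, so that $C\sum_{j\ge L}b_j\le1/2$. By induction, $a_n$ is bounded. Taking upper limits then gives $\limsup a_n\le2C\Delta^Lm_\Pi(K)$.

If $F\subset K$ is a maximal $n$-separated set, each point of $K$ is $n$-close to a point of $F$. By Lemma \ref{discs},
\[
f^n_*m_K\le\frac{C}{m_\Pi(K)}\sum_{x\in F}J_n(x)^{-1}m_{\frac12W_n(x)},
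\]
which proves \eqref{dom}.

The limit $\mu$ satisfies a bound of the same form. So it has a bounded density if $s=0$, and in general $\mu(S_\ve)\le C\ve^\beta$. Since $f$ is continuous off $S$, $\mu$ is invariant. By the Borel-Cantelli lemma, for almost every backward orbit there is $\delta>0$ with $x_{-n}\notin S_{\delta\lambda^{-n}}$ for all $n\ge0$. The backward images of its local unstable manifold of radius $\delta$ then avoid $S$.

Finally, attach to each point of $W_n(x)$ its history, that is, its $n$ preimages and symbols along $f^n_x$, continued further into the past by a fixed dummy value. Inequality \eqref{dom} remains true in the compact space of histories. Along a subsequence, the averages of its left side converge to the natural extension of $\mu$. The lifted discs are equicontinuous, and by Lemma \ref{discs}(i) their limits as $n\to\infty$ are local unstable manifolds. So the natural extension is dominated by an integral of volumes on local unstable manifolds. It therefore vanishes on every Borel set that meets each unstable manifold in a set of zero volume. This means that its conditional measures are absolutely continuous.
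\end{proof}

\begin{lemma}\label{basins}
If $\sum b_n<\infty$ and $\sigma<1$, there are finitely many ergodic measures, of the kind given by Lemma \ref{srb}, whose basins cover Lebesgue almost all of $R$.
\end{lemma}

\begin{proof}
Extend $f$ to $D(R,r)$ by using the branch of a nearest piece. Let $(\varphi_j)$ be a dense sequence of continuous functions on $D(R,r)$, closed under change of sign. Wherever the forward orbit is defined, put
\[
V(x):=\Big(\limsup_n\frac1n\sum_{k<n}\varphi_j(f^kx)\Big)_j .
\]
For $0<\delta\le r/2$, let $G_\delta$ be the set of $x\in G$ with $f^nx\notin S_{\delta\sigma^n}$ for all $n\ge0$. By \eqref{dom} and (H2), for every seed $K$,
\begin{equation}\label{good}
f^n_*m_K(G_\delta)\ge1-C\delta^\beta\qquad(n\ge n(K)),
\end{equation}
with $C$ independent of $K$.

Let $W,W'$ be discs at distance at most $\eta(\delta)$, where $\eta(\delta)$ is so small that $|f^n_x\pi x-f^nx|\le\delta\sigma^n/4$ in Lemma \ref{discs}(iii). Restrict $\pi$ to $G_\delta\cap\frac12W$. The orbit of $\pi x$ uses the same branches as that of $x$, so $V(\pi x)=V(x)$. We claim that
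\begin{equation}\label{hol}
m_W(\pi^{-1}O)\le C\,m_{W'}(O)\qquad\text{for Borel sets }O\subset W'.
\end{equation}
We may assume that $O$ is compact. Put $\rho=\delta\sigma^n$. Take a maximal set $F\subset\pi^{-1}O$ in which no two points $x,x'$ with the same $n$-word satisfy $x'\in B_n(x,\rho)$. The sets $B_n(x,\rho)$, $x\in F$, cover $\pi^{-1}O$. Let $B'(x)\subset W'$ be the set in Lemma \ref{discs}(iii) with radius $\rho/8$.

Suppose that $B'(x)$ meets $B'(x')$. By induction on $k\le n$, the points $x$ and $x'$ have the same $k$-word, and
\[
|f^kx-f^kx'|\le\rho/4+\delta\sigma^k/2<\delta\sigma^k .
\]
By Lemma \ref{discs}(i), $x'\in B_n(x,\rho)$, so $x=x'$. Thus the sets $B'(x)$ are disjoint. Comparing measures gives $m_W(\pi^{-1}O)\le Cm_{W'}(D(O,\rho))$, and \eqref{hol} follows as $n\to\infty$.

Now fix $\delta$ with $C\delta^\beta\le1/2$ in \eqref{good}, and a finite $\eta(\delta)$-dense set $\cW'\subset\cW$. Let $A$ be the preimage under $V$ of a Borel set, and suppose that $A\cap R$ has positive Lebesgue measure. Then $A$ contains a seed $K$ and carries all the measures $f^n_*m_K$. By \eqref{dom} and \eqref{good}, some disc $W$ has $m_{\frac12W}(A\cap G_\delta)\ge1/(2C_0)$. By \eqref{hol}, $\sum_{W'\in\cW'}m_{W'}(A)$ is at least a positive constant independent of $A$. So the number of disjoint sets $A$ of this kind is bounded. It follows that, outside a Lebesgue null set, $V$ takes only finitely many values on $R$.

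Let $v$ be a value taken on a set of positive measure, and put $A=\{V=v\}$. Take a seed $K\subset A$ and a measure $\mu$ as in Lemma \ref{srb}. Let $Q$ be a compact set disjoint from $A$, and let $\delta$ be arbitrary. If $W_k\to W'$ in $\cW$ and $\ve_k\to0$, then \eqref{hol} gives
\[
m_{\frac12W_k}\big(A\cap G_\delta\cap D(Q,\ve_k)\big)\le C\,m_{W'}\big(A\cap D(Q,\ve_k+o(1))\big)\to0 .
\]
By compactness of $\cW$, the measure $m_{\frac12W}(A\cap G_\delta\cap D(Q,\ve))$ tends to zero with $\ve$, uniformly in $W$. Together with \eqref{dom} and \eqref{good}, this yields $\mu(Q)\le C\delta^\beta$. Hence $\mu(Q)=0$, and $\mu(A)=1$. By Birkhoff's theorem, $v=(\int\varphi_j\,d\mu)_j$ and $\mu$ is ergodic. So $A$ is contained in the basin of $\mu$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{expanding}]
In Theorem \ref{expanding}, take $s=0$. Then (H1) holds with any $\sigma<1$, and (H2) holds by Remark \ref{rem:H2}. In both cases, Theorem \ref{entropy} gives $h(\nu)\le\chi_1+\dots+\chi_u-\log\lambda$ for every singular ergodic $\nu$. Now apply Lemmas \ref{boundary}, \ref{srb} and \ref{basins}. When $s=0$, every ergodic absolutely continuous measure has a basin of positive volume, so it is one of the measures found.
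\end{proof}

\begin{proof}[Proof of Corollary \ref{cube}]
Use the maximum norm. Then (H2) holds with $\beta=1$, and the first half of (H1) holds with $\kappa=3/8$. For the second half, let $|v|=1$ and $|w^s|\ge|w^u|$. Then $t:=|v^u|<1$, and
\[
\lambda t-\tfrac\lambda8(1-t)\le|w^u|\le|w^s|\le\tfrac\lambda8(1+2t).
\]
So $t\le2/7$, and we may take $\sigma=11\lambda/56$.

If $\lambda>5$, take $r$ so small that $\Delta\le4$. Lemma \ref{packing} gives $b_n\le C(4/5)^n$, and Lemma \ref{srb} applies.

If $\lambda\le5$, then $\sigma<1$, and case (i) follows from Theorem \ref{main}. In the other two cases, we check the hypothesis of Lemma \ref{boundary}. Let $\nu$ be ergodic and singular. For all $n\in\mathbb Z$, pull back by $Df^n_\omega$ the directions of the cutting planes through $x_n$, and let $E(\omega)$ be their intersection. This subspace is invariant, and finitely many of the planes suffice to define it. Fixing these planes and the corresponding words confines $x_0$ to an intersection of fixed surfaces. So Lemma \ref{ruelle} applies with $Z_0=x_0$:
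\[
h(\nu)\le\big(\nu(x_0\in S^x)+\nu(x_0\in S^y)\big)\log2+\sum\theta_j^+ .
\]
The unstable Oseledets plane is transverse to the vertical direction. Hence $E$ has at most one positive exponent, and it has none if $\nu(x_0\in S^x\cap S^y)>0$. In case (ii), we get $h(\nu)\le\max\{\log4,\ \log2+\chi_1\}$. In case (iii), each of the two probabilities in the display is at most $1/(N+1)$, so $h(\nu)\le\chi_1+(\log4)/(N+1)$. Since $\chi_2\ge\log\lambda$, in both cases $h(\nu)<\chi_1+\chi_2$.
\end{proof}

\begin{remark}
Case (ii) covers the case $N=1$ of \cite{Zhang}, which is the one worked out there, and it does not need (A3). For maps that are not both analytic and injective, we do not recover the statement of \cite{Zhang} in the range $N\ge2$, $2^{1/N}<\lambda\le4^{1/(N+1)}$.
\end{remark}

\section{Examples}

The first example satisfies the assumptions of Theorem \ref{main}, although its complexity grows faster than its weakest expansion.

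\begin{example}
Cut the prism $R=\{0\le y\le x\le1,\ 0\le z\le1\}$ by the planes $x=1/2$, $y=x/3$ and $y=2x/3$ into six pieces, numbered $k=0,\dots,5$. On each piece, let $j$ be the integer part of $3y/x$. Let $c=0$ if $x<1/2$ and $c=1/3$ if $x>1/2$. For $1<a<3/2$ and small $b$, define $f(x,y,z)=(x',y',z')$ by
\[
x'=(a+bz)(x-c),\qquad y'=x'\Big(\frac{3y}{x}-j\Big),\qquad z'=\frac{z+2k}{12}.
\]
The branches are analytic, since they are polynomial when $c=0$. Their images are disjoint subsets of $R$, and the cutting planes are vertical.

For $b=0$, the $(x,y)$-block of $Df$ is triangular with diagonal entries at least $a$. So (H1) holds with $\sigma<1$ for the norm $|v^u|=M|v_x|+|v_y|$ with $M$ large, and it persists for small $b$. Thus Theorem \ref{main} applies. On the other hand, $3^n$ smoothness domains of $f^n$ meet along the edge $x=y=0$, where the weakest expansion is less than $(3/2)^n$.
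\end{example}

The next two examples are built on the folded triangle of Kruglikov and Rypdal \cite[Example 1]{KR}, rescaled to make it hyperbolic.

\begin{example}[one direction of instability]
On the pyramid $R=\{0\le x\le2z\le2,\ |y|\le z\}$, put
\[
f(x,y,z)=\Big(\frac32|x-z|,\ \frac y4+\frac z2\operatorname{sgn}(x-z),\ \frac34z\Big).
\]
This map has two affine branches and sends $R$ into itself. It is injective, because the two images lie on opposite sides of $y=0$. With $|v^u|=|v_x|$ and $|v^s|=10\max\{|v_y|,|v_z|\}$, assumptions (H0)--(H2) hold with $\lambda=27/20$, $\kappa=5/9$ and $\sigma=3/4$. Every orbit converges to the apex, so there is no SRB measure. Thus Theorem \ref{main} fails for $d=3$ and $u=1$.
\end{example}

\begin{example}[a non-injective map]
On $R=\{0\le x\le2z\le2,\ 0\le y\le1\}$, put
\[
f(x,y,z)=\Big(\frac32|x-z|,\ |2y-1|,\ \frac34z\Big).
\]
With $|v^u|=\max\{|v_x|,|v_y|\}$ and $|v^s|=10|v_z|$, assumptions (H0)--(H2) hold with $u=2$ and the same constants. Every invariant measure is carried by the segment $x=z=0$, so none is an SRB measure. Thus injectivity cannot be omitted.
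\end{example}

\begin{example}[finite smoothness]
For every finite order of smoothness, Buzzi \cite{BuzziNo}, building on \cite{TsujiiSing}, constructed a piecewise expanding planar map $g$ of that smoothness with no absolutely continuous invariant probability measure. Number its pieces $k=0,\dots,n-1$. For $p$ in the $k$th piece and $0<z<1$, put
\[
f(p,z)=\Big(g(p),\ \frac{z+2k}{2n}\Big).
\]
This map is injective and hyperbolic, with $u=2$ and vertical discontinuities. An SRB measure for $f$ would project to an absolutely continuous invariant measure for $g$. Thus analyticity cannot be replaced by any finite order of smoothness in Theorem \ref{main}.
\end{example}

\end{document}
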